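# Every affine-invariant code has an optimal tester

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaufman and Sudan proved that a linear affine-invariant code on $\mathbb F_q^n$ characterized by the orbit of a $Q$-local constraint is testable, with soundness about $1/Q^2$. Optimal soundness has been known only for tests of special shapes. We show that every such code has a $3Q$-query test that rejects words at distance $\delta$ with probability at least $\min\{1/(100q),\,4Q\delta/5\}$. For small $\delta$, we also determine the query complexity of every linear affine-invariant property up to a factor $O(q)$.

Minzer and Zheng asked whether the unmodified orbit test is always optimal. The answer is yes over prime fields, once redundant queries are discounted, and no over every other finite field. For the classical flat test we obtain the sharp dependence on the field size. The proofs are elementary.

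## 1. Introduction

### 1.1 Setting

Let $\mathbb F=\mathbb F_q$ with $q=p^s$, let $Y=\mathbb F^n$, and let $K$ be a finite field of characteristic $p$. A *code* is a $K$-linear space $C$ of functions $Y\to K$ that is closed under composition with all affine maps $Y\to Y$, invertible or not. The code being tested is assumed nonzero and proper. We write $\delta(f,C)$ for relative Hamming distance, and $|h|$ for the support size of a function $h$.

A *check* is a function $h:\mathbb F^k\to K^r$, for any $k$ and $r$. Put $\langle u,h\rangle=\sum_xu(x)h(x)$. The *$h$-test* picks a uniform affine map $T:\mathbb F^k\to Y$ and accepts $f$ if $\langle f\circ T,h\rangle=0$. It makes $|h|$ queries. Let $\operatorname{rej}_h(f)$ be its rejection probability, and put
$$C(h)=\{f:\operatorname{rej}_h(f)=0\}.$$
This is a code. The check is *valid* for $C$ if $C\subseteq C(h)$, and it *characterizes* $C$ if $C=C(h)$. The latter is the usual notion of a single-orbit characterization.

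More generally, a *$Q$-local characterization* of $C$ is a distribution $\nu$ on valid checks with $|h|\le Q$ such that
$$\Pr_{h\sim\nu}[f\notin C(h)]\ge \tfrac12\qquad\text{for every }f\notin C .$$
This condition concerns exact membership only. It says nothing about how many maps $T$ reject $f$. We use three parameters of $C$:

- $D$ is the minimum weight of a nonzero word of $C^\perp$.
- $L$ is the least integer such that words of weight at most $L$ span $C^\perp$.
- $\Lambda$ is the least $Q$ for which $C$ has a $Q$-local characterization.

Clearly $D\le L\le\Lambda$, and $\Lambda\le|h|$ whenever $h$ characterizes $C$.

### 1.2 Previous results

A test with perfect completeness and $Q$ uniformly distributed queries rejects with probability at most $\min\{1,Q\delta\}$. It is called *optimal* if it meets this bound up to a factor depending only on $q$.

**General checks.** Kaufman and Sudan [KS] proved $\operatorname{rej}_h(f)\ge\min\{\delta/2,\Omega(1/Q^2)\}$, where $Q=|h|$. This gives a tester with $O(Q^3+Q/\delta)$ queries. Kaufman and Oppenheim [KO] obtained a bound proportional to $Q\delta$, again only up to a threshold that is inverse polynomial in $Q$.

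**Flat tests.** The test that reads an entire $t$-dimensional flat is optimal. This was proved by Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman [BKSSZ] for binary Reed–Muller codes, by Haramaty, Shpilka and Sudan [HSS] for all Reed–Muller codes, and by Haramaty, Ron-Zewi and Sudan [HRS] for lifted codes. The best bound, $q^{-O(1)}\min\{1,q^t\delta\}$, is due to Kaufman and Minzer [KM]. However, $q^t$ can be polynomially larger than the size of the smallest characterization [RS].

**Other special tests.** Minzer and Zheng [MZ] treated checks that factor into polynomials in small disjoint sets of variables, including the Reed–Muller check of Ron-Zewi and Sudan [RS]. They asked whether every local test of an affine-invariant code is optimal. Kelman, Meir and Zheng [KMZ] proved optimality for tests that sample sufficiently many random points of a subspace. Their 2026 paper lists improving the general soundness bound of [KS] as an open direction.

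### 1.3 New results

**Theorem 1 (Main theorem).** *Let $\nu$ be a $Q$-local characterization of $C$, and let $h_0\in C^\perp$ have weight $D$. Draw $h\sim\nu$ and run the $h$-test once. Also run the $h_0$-test $\lceil Q/D\rceil$ times independently. Accept if all runs accept.*

*This test makes at most $3Q$ queries, accepts every codeword, and rejects every $f$ with probability at least*
$$\min\Big\{\frac1{100q},\ \frac45\,Q\,\delta(f,C)\Big\}.$$

Let $\operatorname{cost}(C,\delta)$ be the least number of queries needed to distinguish $f\in C$ from $\delta(f,C)\ge\delta$, allowing adaptivity and two-sided error $1/3$.

**Theorem 2 (Query complexity).** *The following hold for every code $C$, with absolute implied constants.*

*(a) $\operatorname{cost}(C,\delta)=O(q\Lambda+1/\delta)$ for all $\delta>0$. Moreover, $\operatorname{cost}(C,\delta)=\Omega(\Lambda+1/\delta)$ for $q^{-n}\le\delta\le1/(4D)$.*

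*(b) $\Lambda\le L\,(q\lceil\log_qD\rceil)^{s-1}$.*

Thus, for fixed $q$, every affine-invariant code defined by parity checks of weight $L$ is testable with $L\operatorname{polylog}L+O(1/\delta)$ queries. Some dependence on $q$ is unavoidable in this statement [BMSS].

The next theorem answers the question of Minzer and Zheng.

**Theorem 3 (The unmodified test).** *Let $h$ characterize $C$, and put $Q=|h|$.*

*(a) For every $q$, $\ \operatorname{rej}_h(f)\ge\min\{\frac{D}{20qQ},\ \frac56Q\,\delta(f,C)\}$.*

*(b) If $q$ is prime, then $\operatorname{rej}_h(f)\ge\min\{\frac1{20q},\ \frac56D\,\delta(f,C)\}$, and $D$ is the least size of a check characterizing $C$.*

*(c) If $q$ is not prime, there are examples with $Q\to\infty$ in which $\delta(f,C)\ge1/(2q^2D)$ but $\operatorname{rej}_h(f)\le q\,Q^{-1/(3s)}$.*

By (c), the extra runs in Theorem 1 cannot be omitted.

For a code $B$ on $\mathbb F^t$ with $t\le n$, the *lift* of $B$ consists of the functions on $Y$ whose restriction to every $t$-flat lies in $B$. The *flat test* checks this condition on a uniform $t$-flat.

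**Theorem 4 (The flat test).** *For every lifted code $C$, the flat test rejects $f$ with probability at least*
$$\min\Big\{\frac1{20q},\ \frac56q^t\delta(f,C)\Big\}.$$
*The order $1/q$ is sharp. For every odd prime $q$ and all $n>t\ge1$, there is an example with $q^t\delta(f,C)\ge1-1/q$ and rejection probability at most $4/q$.*

By Theorem 1, any sparser characterization gives a better optimal tester. We give one for Reed–Muller codes.

**Theorem 5.** *The degree-$d$ Reed–Muller code over $\mathbb F_q$ is characterized by a check of size at most*
$$q^{p+2}(\gamma_pq)^{(d+1)/q},\qquad \gamma_p=\big(p(p+1)/2\big)^{1/(p-1)}.$$

The check used in [RS, MZ] has $(2^{p-1}+p-1)^{1/(p-1)}>2$ in place of $\gamma_p$. Our constant is smaller for $p\ge5$ and tends to $1$.

### 1.4 Method

We study all sums $\sum_xg(x,Tx)$, ignoring at first that in our case $g(x,y)=f(y)h(x)$. Section 2 shows that such a sum is rarely nonzero only if it can be rewritten with a sparse $g$. We follow [KM, MZ] in locating errors through the poor expansion of the rejecting set. A short moment calculation replaces global hypercontractivity and gives the sharp dependence on $q$.

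Section 3 compares the sparse representation with $f(y)h(x)$ by summing both over products of flats. This shows that a minimum-weight check is always optimal. It also shows that, for words passing such a check, every valid check rejects with probability either $0$ or $\Omega(1/q)$.

## 2. A sparse decomposition theorem

Let $X=\mathbb F^k$ and let $A$ be an $\mathbb F_p$-vector space. For $g:X\times Y\to A$ and affine $T:X\to Y$, put
$$\Phi_g(T)=\sum_xg(x,Tx),\qquad \|g\|=|g|/q^n.$$
A union bound gives $\Pr_T[\Phi_g(T)\ne0]\le\|g\|$. We prove a converse.

**Theorem 6.** *Suppose $\varepsilon:=\Pr_T[\Phi_g(T)\neq0]\le1/(20q)$. For each $(x,y)$ there is a value $c(x,y)$ that $\Phi_g$ takes on at least $9/10$ of the maps with $Tx=y$. These values satisfy*
$$\Phi_c=\Phi_g\qquad\text{and}\qquad\|c\|\le\tfrac65\varepsilon .$$

We first homogenize. Identify $X$ with the hyperplane $x_0=1$ in $U=\mathbb F^{k+1}$. Affine maps $X\to Y$ then become the elements of $\Omega=\operatorname{Hom}(U,Y)$. Choose a set $P\supseteq X$ containing exactly one nonzero vector from each one-dimensional subspace of $U$. The points of $P\setminus X$ have $x_0=0$. The definitions of $\Phi_g$ and $\|g\|$ extend to functions $g:P\times Y\to A$.

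For $x\in P$ and $y\in Y$, the *star* $(x,y)$ is the set $\{T:Tx=y\}$. It has measure $q^{-n}$. Two distinct stars are disjoint if they have the same $x$, and are independent events otherwise.

For $v\in Y$ and $\ell\in U^*$, let $v\ell\in\Omega$ be the map $x\mapsto\ell(x)v$. Since multiplication by $q$ kills $A$,
$$\sum_{\tau\in\mathbb F}\Phi_g(T+\tau v\ell)=\sum_{x:\,\ell(x)\ne0}\ \sum_{\tau\in\mathbb F}g(x,Tx+\tau v).\tag{1}$$

Fix a nontrivial additive character $\omega$ of $\mathbb F$. The characters of $\Omega$ are $\chi_B(T)=\omega(\operatorname{tr}BT)$, for $B\in\operatorname{Hom}(Y,U)$. Define
$$Mu(T)=\mathbb E_{v,\ell}\,u(T+v\ell),$$
with $v$ and $\ell$ uniform. The eigenvalue of $M$ on $\chi_B$ is $\Pr_v[Bv=0]=q^{-\operatorname{rank}B}$.

### 2.1 Two lemmas about stars

**Lemma 7.** *Let $g:P\times Y\to A$, and suppose $S=\operatorname{supp}\Phi_g$ has measure $\mu>0$. Then $S$ has density at least $1-5q\mu$ in some star.*

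*Proof.* We may assume $5q\mu<1$. As in [MZ], we begin with the inequality
$$\Pr_\ell[T+v\ell\in S]\ge1/q\qquad(T\in S,\ v\in Y).\tag{2}$$
To see it, compose $g$ with an $\mathbb F_p$-linear functional that is nonzero on $\Phi_g(T)$. Each term $g(x,Tx+\ell(x)v)$ is then a polynomial over $\mathbb F$ of degree at most $q-1$ in $\ell(x)$. The sum is a polynomial in $\ell$ of total degree at most $q-1$ that is nonzero at $\ell=0$. The Schwartz–Zippel lemma gives (2).

*Fourier weights.* Write $u=1_S=\mu+u_1+u_2+\cdots$, where $u_j$ collects the characters of rank $j$. Each $u_j$ is real. Put $W_j=\mathbb Eu_j^2$. By (2), we have the pointwise inequality
$$z:=qMu=q\mu+u_1+q^{-1}u_2+q^{-2}u_3+\cdots\ \ge\ u.\tag{3}$$
Taking the inner product with $u$ gives
$$q\mu^2+W_1+W_{\ge2}/q\ \ge\ \mu=\mu^2+W_1+W_{\ge2}.$$
Therefore
$$W_{\ge2}\le q\mu^2,\qquad W_1\ge\mu-(q+1)\mu^2>0.\tag{4}$$

*The third moment of $u_1$.* Let $\alpha$ be the largest density of $S$ in a star. Group the rank-one maps $B$ by image, by kernel, or by both. This gives three orthogonal decompositions
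$$u_1=\sum_x\varphi_x=\sum_a\psi_a=\sum_{x,a}\theta_{x,a}.$$
Here $x\in P$, the functional $a$ ranges over $Y^*\setminus\{0\}$ up to scalars, and
$$\varphi_x=\mathbb E[u\mid Tx]-\mu,\qquad\psi_a=\mathbb E[u\mid a\circ T]-\mu,\qquad\theta_{x,a}=\mathbb E[u\mid a(Tx)]-\mu .$$

Clearly $\varphi_x\le\alpha$ and $\theta_{x,a}\ge-\mu$. We also have $\psi_a\le(q-1)\mu$. Indeed, fix $v$ with $a(v)=1$. If $T$ is uniform subject to a given value of $a\circ T$, and $\ell$ is uniform, then $T+v\ell$ is uniform in $\Omega$. So (2) gives $\mathbb E[u\mid a\circ T]\le q\mu$.

Three rank-one maps with sum zero have a common image or a common kernel. Expanding $\mathbb Eu_1^3$ in characters and applying inclusion–exclusion, we get
$$\mathbb Eu_1^3=\sum_x\mathbb E\varphi_x^3+\sum_a\mathbb E\psi_a^3-\sum_{x,a}\mathbb E\theta_{x,a}^3\le(\alpha+q\mu)W_1.\tag{5}$$

*The rank-two term.* A rank-two map is an ordered sum of two rank-one maps in exactly $q(q+1)$ ways, one for each ordered pair of distinct lines in its image. By Cauchy–Schwarz, the rank-two part of $u_1^2$ has $L^2$ norm at most $\sqrt{q(q+1)}\,W_1$. Together with (4), this gives
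$$q^{-1}\,\mathbb E[u_2u_1^2]\le\sqrt{q+1}\,\mu W_1.\tag{6}$$

*Conclusion.* The function $u_1^2$ has no part of rank above two. By Cauchy–Schwarz, (3), (5) and (6),
$$\frac{W_1^2}{\mu}=\frac{(\mathbb E[uu_1])^2}{\mu}\le\mathbb E[uu_1^2]\le\mathbb E[zu_1^2]\le\big(\alpha+2q\mu+\sqrt{q+1}\,\mu\big)W_1 .$$
Divide by $W_1$ and use (4). We obtain $\alpha\ge1-(3q+1+\sqrt{q+1})\mu\ge1-5q\mu$. ∎

**Lemma 8.** *If $\Pr[\Phi_g\ne0]=\varepsilon$, then on every star $\Phi_g$ takes a single value with probability at least $1-2q\varepsilon$.*

*Proof.* Fix a star $(x,y)$ and a functional $\ell$ with $\ell(x)=1$. Choose independently and uniformly a map $T$ in the star, a vector $v\in Y$, and a functional $\ell'$ with $\ell'(x)=0$. Put $T'=T+v\ell'$.

The right side of (1) is the same for $T$ and $T'$. Hence
$$\Phi_g(T)-\Phi_g(T')=\sum_{\tau\ne0}\big(\Phi_g(T'+\tau v\ell)-\Phi_g(T+\tau v\ell)\big).$$
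Each of the $2(q-1)$ maps on the right is uniform in $\Omega$. Therefore
$$\Pr[\Phi_g(T)\ne\Phi_g(T')]\le2(q-1)\varepsilon.$$

The star is a coset of $\operatorname{Hom}(U/\langle x\rangle,Y)$, and $T\mapsto T'$ is the walk $M$ on that group. Its nontrivial eigenvalues lie in $[0,1/q]$. Let $\rho_i$ be the densities in the star of the level sets of $\Phi_g$. Then
$$\Pr[\Phi_g(T)\ne\Phi_g(T')]\ge(1-1/q)\Big(1-\sum_i\rho_i^2\Big)\ge(1-1/q)\big(1-\max_i\rho_i\big).$$
Comparing the two bounds proves the lemma. ∎

### 2.2 Proof of Theorem 6

Extend $g$ by zero to $P\times Y$. Since $2q\varepsilon\le1/10$, Lemma 8 defines $c$ on all of $P\times Y$.

**Step 1: $c$ is sparse.** Call a star *active* if its value of $c$ is nonzero. An active star has measure at most $\varepsilon/0.9$. If the measures of a family of active stars sum to $w$, Bonferroni's inequality gives
$$\varepsilon\ge0.9w-w^2/2.$$
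Suppose $\|c\|>6\varepsilon/5$. Adding active stars one at a time produces a family with $6\varepsilon/5<w\le3\varepsilon\le3/40$. Then $\varepsilon\ge(0.9-3/80)w>5w/6>\varepsilon$, a contradiction.

**Step 2: $\Phi_c=\Phi_g$.** The set $S=\operatorname{supp}\Phi_{g-c}$ has measure at most $\varepsilon+\|c\|\le0.11/q$.

On the star $(x,y)$, each $Tx'$ with $x'\ne x$ is uniform. So $\Phi_c=c(x,y)$ there, except with probability at most $\|c\|\le0.03$. Thus $S$ has density at most $0.13$ in every star. If $S$ were nonempty, Lemma 7 would give a star with density at least $0.45$. Hence $S$ is empty.

**Step 3: $c$ is supported on $X\times Y$.** Put
$$G_x(T,v)=\sum_{\tau\in\mathbb F}(c-g)(x,Tx+\tau v),\qquad\sigma(T,v)=\sum_{x\in P}G_x(T,v).$$
Since $\Phi_{c-g}=0$, identity (1) shows that, for every $\ell$,
$$\sigma(T,v)=\sum_{x:\,\ell(x)=0}G_x(T,v).$$
Thus $\sigma(T+v'\ell,v)=\sigma(T,v)$ for all $v'$ and $\ell$. Rank-one maps generate $\Omega$, so $\sigma$ does not depend on $T$. Taking $\ell=x_0$ gives
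$$\sigma(T,v)=\sum_{x\in P\setminus X}\ \sum_{\tau\in\mathbb F} c(x,Tx+\tau v).\tag{7}$$
For fixed $v$ and uniform $T$, all terms of (7) vanish with probability at least $1-q\|c\|>0$. So $\sigma$ is identically zero.

Now fix $x^*\in P\setminus X$ and $y^*\in Y$. Choose $T$ uniformly in the star $(x^*,y^*)$, and choose $v$ uniformly. In every term of (7) other than $(x,\tau)=(x^*,0)$, the point $Tx+\tau v$ is uniform. These terms therefore vanish simultaneously with positive probability. The remaining term is $c(x^*,y^*)$, so it is zero. ∎

## 3. From sparse decompositions to codewords

### 3.1 Sums over flats

For a function $u$ and a map $\pi$ on its domain, write $\pi_*u(z)=\sum_{\pi(x)=z}u(x)$. Since $\langle f\circ T,h\rangle=\langle f,T_*h\rangle$, a check $h$ is valid for $C$ exactly when every coordinate of every $T_*h$ lies in $C^\perp$.

**Lemma 9 (Isolation).** *Let $z\in Z\subseteq\mathbb F^N$ with $|Z|\le q^j$. Some affine map $\pi:\mathbb F^N\to\mathbb F^j$ has a fibre that meets $Z$ exactly in $z$. In particular, if $0<|u|\le q^j$, then $\pi_*u\neq0$ for some such $\pi$.*

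*Proof.* For uniform $\pi$, the expected number of other points of $Z$ in the fibre of $z$ is $(|Z|-1)q^{-j}<1$. ∎

**Lemma 10.** *Let $g:X\times Y\to A$ satisfy $\Phi_g=0$. Let $V\subseteq Y$ be an $m$-flat, and let $W$ be a fibre of an affine map $X\to\mathbb F^m$. Then*
$$\sum_{x\in W}\sum_{y\in V}g(x,y)=0.$$

*Proof.* Write $V=b+\operatorname{span}(v_1,\dots,v_m)$. Let $\ell_1,\dots,\ell_m$ be any affine functions on $X$. Sum the equation $\Phi_g(T)=0$ over the maps
$$T(x)=b+\sum_i\tau_i\ell_i(x)v_i,\qquad\tau\in\mathbb F^m.$$
If some $\ell_i(x)=0$, the contribution of $x$ is a multiple of $q$ and vanishes. Otherwise $T(x)$ runs through $V$ once. Hence
$$\sum_x\Big(\prod_i\ell_i(x)^{q-1}\Big)\sum_{y\in V}g(x,y)=0.$$
The indicator of $W$ has the form $\prod_{i\le m}(1-\ell_i^{q-1})$. It is a linear combination of products of the displayed kind, because the constant $1$ is an affine function. ∎

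For the rest of the paper, $h_0\in C^\perp$ denotes a word of weight $D$. It is a valid check for $C$, with $k=n$.

**Lemma 11.** *If $f\in C(h_0)$ and $q^m\ge D$, then $f$ sums to zero on every $m$-flat.*

*Proof.* Apply Lemma 10 to $g(x,y)=f(y)h_0(x)$. By Lemma 9, we can choose $W$ to meet $\operatorname{supp}h_0$ in exactly one point. ∎

### 3.2 Witnesses

A *witness* for $(h,f)$ is a function $c:X\times Y\to K^r$ such that $\|c\|\le1/(2q)$ and
$$\langle f\circ T,h\rangle=\Phi_c(T)\qquad\text{for all }T.$$
By Theorem 6, if $\operatorname{rej}_h(f)\le1/(20q)$, there is a witness with $\|c\|\le\frac65\operatorname{rej}_h(f)$. Write $c_y=c(\cdot,y)$ for its columns, and put $E=\{y:c_y\ne0\}$.

**Lemma 12.** *Let $c\ne0$ be a witness, and choose $b\in E$ with $|c_b|$ minimal. Let $m$ be the largest integer with $|E|\le q^{n-m}$. Then:*

1. *$2|c_b|\le q^m$.*
2. *There is an $m$-flat $V$ with $\lambda:=\sum_{y\in V}f(y)\neq0$ such that $\pi_*c_b=\lambda\,\pi_*h$ for every affine $\pi:X\to\mathbb F^m$.*
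3. *If $h$ is valid for $C$, then $|c_b|\ge D$. Consequently $|E|\le\|c\|q^n/D$.*

*Proof.* We have $0\le m\le n$ and $|E|>q^{n-m-1}$. Thus
$$|c_b|\le\|c\|q^n/|E|<\|c\|q^{m+1}\le q^m/2,$$
which is part 1.

By Lemma 9 with $j=n-m$, there is an $m$-flat $V$ with $V\cap E=\{b\}$. Apply Lemma 10 to $f(y)h(x)-c(x,y)$. It gives $\pi_*c_b=\lambda\pi_*h$ for every $\pi$. By part 1 and Lemma 9, some $\pi$ has $\pi_*c_b\ne0$. So $\lambda\ne0$, which proves part 2.

For this $\pi$, the function $\pi_*h$ is nonzero and has support size at most $|c_b|$. Embed $\mathbb F^m$ in $Y$. If $h$ is valid, the coordinates of $\pi_*h$ become words of $C^\perp$, and at least one is nonzero. So $|c_b|\ge D$. ∎

**Lemma 13.** *Let $h\neq0$, and let $c$ be a witness with $|E|\le q^{n-1}/(2|h|)$. Then $\delta(f,C(h))\le\|c\|/|h|$.*

*Proof.* We induct on $|E|$. If $c=0$, then $f\in C(h)$. Otherwise apply Lemma 12.

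Since $q^m>q^{n-1}/|E|\ge2|h|$, we have $|c_b-\lambda h|\le q^m$. All pushforwards of $c_b-\lambda h$ to $\mathbb F^m$ vanish. So $c_b=\lambda h$ by Lemma 9.

Subtract $\lambda$ from $f(b)$ and set the column $c_b$ to zero. The result is a witness for the new function. This changes one value of $f$ and removes exactly $|h|$ points from the support of $c$. ∎

**Proposition 14.** *If $h$ is valid for $C$ and $Q=|h|\ge D$, then*
$$\operatorname{rej}_h(f)\ge\min\Big\{\frac D{20qQ},\ \frac56Q\,\delta(f,C(h))\Big\}.$$

*Proof.* Suppose $\varepsilon=\operatorname{rej}_h(f)\le D/(20qQ)$. Take a witness with $\|c\|\le6\varepsilon/5$. By Lemma 12(3), $|E|\le\|c\|q^n/D\le q^{n-1}/(2Q)$. Now apply Lemma 13. ∎

This proves Theorem 3(a). For $h=h_0$, the first term in the minimum is $1/(20q)$.

**Proposition 15.** *If $f\in C(h_0)$ and $h$ is valid for $C$, then either $\operatorname{rej}_h(f)=0$ or $\operatorname{rej}_h(f)>1/(20q)$.*

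*Proof.* Otherwise there is a nonzero witness. Lemma 12 then gives an $m$-flat, with $q^m\ge D$, on which $f$ has nonzero sum. This contradicts Lemma 11. ∎

### 3.3 Proof of Theorem 1

Put $R=\lceil Q/D\rceil$. Since $D\le Q$, the number of queries is at most $Q+RD\le3Q$. Codewords are accepted because all the checks are valid.

Suppose $f$ is rejected with probability $\varepsilon<1/(100q)$. Put $\varepsilon_0=\operatorname{rej}_{h_0}(f)\le\varepsilon$. Since $(1-\varepsilon_0)^R\ge1-\varepsilon$, we have
$$R\varepsilon_0\le-\ln(1-\varepsilon)\le1.01\,\varepsilon.$$
By Proposition 14, there is $f'\in C(h_0)$ with
$$\delta(f,f')\le\frac{6\varepsilon_0}{5D}\le\frac{5\varepsilon}{4Q}.$$
Every query is uniformly distributed, so
$$\mathbb E_{h\sim\nu}\operatorname{rej}_h(f')\le\varepsilon+Q\,\delta(f,f')\le\frac94\varepsilon<\frac1{40q}.$$

If $f'\notin C$, then $f'\notin C(h)$ with probability at least $1/2$. By Proposition 15, the expectation above would then exceed $1/(40q)$. Hence $f'\in C$, and $\varepsilon\ge\frac45Q\,\delta(f,C)$. ∎

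### 3.4 Proof of the soundness bound in Theorem 4

Let the coordinates of $h:\mathbb F^t\to K^r$ form a basis of $B^\perp$. Then $|h|=q^t$, by translation invariance, and $C(h)$ is the lift $C$.

Choose a uniform $T$, and then a uniform $t$-flat containing its image. By symmetry this flat is uniform. If the restriction of $f$ to the flat lies in $B$, so does $f\circ T$. Thus the flat test rejects with probability at least $\varepsilon=\operatorname{rej}_h(f)$.

Suppose $\varepsilon\le1/(20q)$, and take the witness from Theorem 6. We have $c(x,y)\ne0$ exactly when most maps in the star $(x,y)$ reject. The set of rejecting maps is invariant under precomposition with translations of $X$. So this condition does not depend on $x$, and every nonzero column has full support.

It follows that $|E|=\|c\|q^{n-t}\le q^{n-1}/(2q^t)$. Lemma 13 gives $\delta(f,C)\le\frac65\varepsilon q^{-t}$. ∎

## 4. Query complexity, prime fields and Reed–Muller codes

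### 4.1 Two standard lemmas

**Lemma 16.** *If $h\ne0$, every nonzero $f\in C(h)$ has relative weight at least $1/|h|$.*

*Proof.* Choose $b$ with $f(b)\ne0$ and $x^*\in\operatorname{supp}h$. Let $T$ be uniform subject to $Tx^*=b$. Some other $x\in\operatorname{supp}h$ must have $f(Tx)\ne0$. Each such $Tx$ is uniform, so a union bound finishes the proof. ∎

Monomials $x^e$ are *reduced*, meaning $0\le e_i<q$. For $0\le j<s$, let $w_j(e)$ be the sum of the $j$-th base-$p$ digits of the $e_i$. Call $w(e)=(w_0(e),\dots,w_{s-1}(e))$ the *type* of $x^e$. The following facts go back at least to [KS].

**Lemma 17.** *Let $C$ be a code over a field $K\supseteq\mathbb F$.*

1. *$C$ is spanned by monomials.*
2. *Suppose $x^e\in C$ and the $j$-th digit of $e_i$ is nonzero. Subtracting $p^j$ from $e_i$ gives a monomial in $C$. So does transferring $p^j$ from $e_i$ to another exponent $e_{i'}$, provided $e_{i'}+p^j<q$.*
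3. *If $x^e\in C$ and $w(e')\le w(e)$ coordinatewise, then $x^{e'}\in C$.*

*Proof.* For $f=\sum_ef_ex^e\in C$, we have
$$f(\tau_1x_1,\dots,\tau_nx_n)=\sum_e\tau^ef_ex^e.$$
The functions $\tau\mapsto\tau^e$ are linearly independent, so each $f_ex^e$ lies in $C$. This proves part 1.

For part 2, substitute $x_i+1$ or $x_i+x_{i'}$ for $x_i$. The desired monomial is the only term with its exponent of $x_i$. Its coefficient $\binom{e_i}{p^j}$ is nonzero by Lucas's theorem.

Part 3 follows by deleting and transferring digits one unit at a time. ∎

### 4.2 Proof of Theorem 2

**(a)** For the upper bound, repeat the test of Theorem 1 $O(q+1/(\Lambda\delta))$ times.

For the lower bound, put $N=\operatorname{cost}(C,\delta)$. We use the normal form for testers of linear codes due to Ben-Sasson, Harsha and Raskhodnikova [BHR]. It gives a distribution on sets $S\subseteq Y$ with $|S|\le N$ such that
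$$\delta(g,C)\ge\delta\quad\Longrightarrow\quad\Pr_S\big[g|_S\notin C|_S\big]\ge\tfrac13 .$$

Let $g$ be the indicator of a uniform set of $\lceil\delta q^n\rceil$ points. Its relative weight lies in $[\delta,2\delta]$. By Lemma 16, $C$ has relative distance at least $1/D\ge4\delta$, so $\delta(g,C)\ge\delta$. The set $S$ meets the support of $g$ with probability at most $2\delta N$. Hence $N\ge1/(6\delta)$.

To show $\Lambda\le2N$, fix $f\notin C$, and let $C_f$ be the smallest code containing $f$. We claim that some $g\in C_f$ has $\delta(g,C)\ge1/(2D)$.

- If $f\in C(h_0)$, take $g=f$ and use Lemma 16.
- Otherwise the functional $\langle\cdot,h_0\rangle$ is nonzero on $C_f$. Averaging over $C_f$ gives a $g$ with $\Pr_{a\in Y}[\langle g(\cdot+a),h_0\rangle\ne0]\ge1/2$. This probability is at most $D\,\delta(g,C)$.

Now take the union of two independent sets $S$. Let $h$ list all words of $C^\perp$ supported in this union. The check $h$ is valid, and $|h|\le2N$. With probability at least $5/9$ we have $g\notin C(h)$, and therefore $f\notin C(h)$. Thus $\Lambda\le2N$.

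**(b)** Extend scalars to a field containing both $K$ and $\mathbb F$, and call the resulting code $C'$. Among the types of monomials on $Y$, call a type *good* if its monomials lie in $C'$, and *bad* otherwise. This is well defined by Lemma 17. Put $m=\lceil\log_qD\rceil$. Since $C\ne0$, we have $m\ge1$.

We claim that every good type has $w_j<m(q-1)$ for all $j$. Otherwise, by Lemma 17(3), $C'$ contains
$$\prod_{i=1}^{m(q-1)/(p-1)}x_i^{(p-1)p^j}.$$
Identify the variables within $m$ groups of equal size. The result is the function $\prod_{i\le m}x_i^{q-1}$, which has nonzero sum on an $m$-flat. This contradicts Lemma 11, whose conclusion extends linearly from $C$ to $C'$.

The minimal bad types therefore form an antichain in $\{0,\dots,m(q-1)\}^s$. There are at most $(qm)^{s-1}$ of them. For each, choose a monomial of that type and a word of $C^\perp$ of weight at most $L$ that is not orthogonal to it.

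Let $h$ be the check whose coordinates are these words. Over the extended field, its code contains $C'$ and, by Lemma 17(3), contains no monomial of bad type. By Lemma 17(1), that code equals $C'$. So $C(h)=C$, and $|h|\le L(qm)^{s-1}$. ∎

### 4.3 Proof of Theorem 3(b)

For prime $q$, the type of a monomial is its degree. By Lemma 17, $C$ consists of all polynomials of degree at most some $d<n(q-1)$.

Suppose $\varepsilon=\operatorname{rej}_h(f)\le1/(20q)$. By Theorem 6 and Lemma 12(3), there is a witness $c$ with $|E|/q^n\le6\varepsilon/(5D)$. It suffices to find a codeword that agrees with $f$ outside $E$.

Some polynomial of degree $d+1$ fails the $h$-test. Hence $\langle x^e,h\rangle\ne0$ for some monomial $x^e$ on $X$ of degree at most $d+1$. Choose a linear functional $\xi:K^r\to K$ with $\xi(\langle x^e,h\rangle)=1$, and put
$$g(x,y)=\xi\big(f(y)h(x)-c(x,y)\big),\qquad G(y)=\sum_xx^eg(x,y).$$
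Then $G=f$ outside $E$.

Since $\Phi_g=0$, for every affine $T$ and every $\tau\in\mathbb F^k$ we have
$$\sum_xg\big(x,T(\tau_1x_1,\dots,\tau_kx_k)\big)=0.$$
The coefficient of $\tau^e$ on the left equals the coefficient of $\tau^e$ in $G(T(\tau))$. So no function $G\circ T$ contains this monomial.

Suppose $\deg G>d$. The pullbacks of $G$ along affine maps $\mathbb F^{\max(n,k)}\to Y$ span a code. By Lemma 17, this code contains $x^e$. Restricting to $\mathbb F^k$ writes $x^e$ as a linear combination of functions $G\circ T$, a contradiction. Hence $G\in C$.

Finally, $h_0$ itself characterizes $C$. Otherwise it would be orthogonal to all polynomials of degree at most $d+1$. Multiply it by an affine function that vanishes at some but not all points of its support. The product would be a nonzero word of $C^\perp$ of weight less than $D$. ∎

### 4.4 Proof of Theorem 5

We follow the product construction of [RS, MZ], with a new basic polynomial. Put $a=q-q/p$. Let $H(x_1,\dots,x_p)$ be the sum of all monomials of degree $q-p$. For distinct $x_i$, the divided-difference formulas give
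$$H(x)=\sum_i\frac{x_i^{q-1}}{\prod_{j\ne i}(x_i-x_j)},\qquad\sum_i\frac1{\prod_{j\ne i}(x_i-x_j)}=0.$$
So $H$ vanishes when the $x_i$ are distinct and nonzero. Consequently $|H|\le\binom{p+1}2q^{p-1}$.

A monomial of degree at most $p(q-1)$ sums to zero over $\mathbb F^p$ unless it is $\prod_ix_i^{q-1}$. Thus $H$ is orthogonal to every polynomial of degree less than $pa$, while $\langle\prod_ix_i^a,H\rangle\ne0$.

Write $d+1=upa+\rho$ with $0\le\rho<pa$. Take $u$ blocks of $p$ variables, followed by $p+2$ further variables $z$. For each $z^e$ of degree at least $\rho$, let $\theta_e$ be the function such that $\langle\cdot,\theta_e\rangle$ extracts the coefficient of $z^e$. Let $h$ have the coordinates
$$H(x^{(1)})\cdots H(x^{(u)})\,\theta_e(z).$$
Then $|h|\le q^{p+2}|H|^u\le q^{p+2}(\gamma_pq)^{(d+1)/q}$.

A monomial of degree at most $d$ has degree less than $pa$ in some block, or degree less than $\rho$ in $z$. So $h$ is valid.

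Conversely, suppose $C(h)$ contains a polynomial of degree greater than $d$. By adding dummy variables, we may assume $n\ge k=up+p+2$. By Lemma 17, $C(h)$ contains a monomial of some degree $d'$ with $d<d'\le d+q-1<ka$.

Repeatedly transfer a power of $p$ into the first exponent that is smaller than $a$. Take it either from a later variable, or from a non-leading digit of an earlier exponent that exceeds $a$. Each transfer is allowed by Lemma 17(2), since $a-1+q/p<q$. Earlier exponents remain at least $a$, so the process terminates.

The final exponent vector is $(a,\dots,a,b,0,\dots,0)$ with $b<a$, and it is supported on the first $k$ variables. Its first $up$ entries equal $a$, and the others sum to at least $\rho$. This monomial is not orthogonal to $h$, a contradiction. ∎

## 5. Counterexamples

### 5.1 Proof of Theorem 3(c)

Let $s\ge2$ and $K=\mathbb F$, and let $n$ be large. Put $t=\lfloor n(p-1)/(q-1)\rfloor+1$. Since $s(p-1)/(q-1)\le2/3$, we have $q^t\le q\,p^{2n/3}$.

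Define a check $h=(h_1,h_2)$ on $\mathbb F^n$ as follows:

- $\langle u,h_1\rangle$ is the sum of $u$ over $\mathbb F^t\times\{0\}$.
- $\langle u,h_2\rangle$ is the coefficient of $\prod_ix_i^{p-1}$ in $u$.

Put $C=C(h)=C(h_1)\cap C(h_2)$. Then $q^t\le Q\le q^n$. With $\operatorname{Tr}:\mathbb F\to\mathbb F_p$ the trace, define
$$\eta=\prod_{i=1}^n\big(1-\operatorname{Tr}(x_i)^{p-1}\big),\qquad g=\prod_{i=1}^n\big(-x_i^{p-1}\big),\qquad f=\eta-g.$$
The function $\eta$ has relative weight $p^{-n}$. We have $g\in C(h_1)$, because $\deg g<t(q-1)$. Clearly $g\notin C(h_2)$.

**Claim.** $f\in C(h_2)$.

Fix an affine map $T$ with coordinates $\ell_i$. Treat $z_{j,a}=x_j^{p^a}$, for $0\le a<s$, as formal variables. Then $\operatorname{Tr}(\ell_i)$ is affine in these variables, and its terms in the $z_{j,0}$ form the linear part of $\ell_i$. So $\eta\circ T$ and $g\circ T$ have formal degree at most $n(p-1)$, and they have the same coefficient of $\prod_jz_{j,0}^{p-1}$.

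It remains to show that no other formal monomial $\prod z_{j,a}^{\,n_{j,a}}$ of degree at most $n(p-1)$ reduces to $\prod_jx_j^{p-1}$. For such a monomial, each sum $\sum_an_{j,a}p^a$ is positive and congruent to $p-1$ modulo $q-1$. Reducing modulo $p-1$ shows that $\sum_an_{j,a}$ is a positive multiple of $p-1$. By the degree bound, it equals $p-1$ for every $j$. Therefore
$$p-1\le\sum_an_{j,a}p^a\le(p-1)p^{s-1}\le q-1.$$
The congruence now forces the middle sum to equal $p-1$. Hence $n_{j,0}=p-1$ for every $j$, which proves the claim.

By the claim, and since $g\in C(h_1)$,
$$\operatorname{rej}_h(f)=\operatorname{rej}_{h_1}(\eta)\le q^tp^{-n}\le q\,p^{-n/3}\le q\,Q^{-1/(3s)}.$$
On the other hand, $g\in C(h_1)\setminus C$. Lemma 16 gives $\delta(g,C)\ge q^{-t}$, so
$$\delta(f,C)\ge q^{-t}-p^{-n}\ge q^{-t}/2.$$

Finally, $C$ contains all polynomials of degree less than $n(p-1)$. In particular, it contains every function of $t-2$ affine forms. By Lemma 9, $D>q^{t-2}$. Hence $\delta(f,C)\ge1/(2q^2D)$. ∎

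### 5.2 Sharpness in Theorem 4

The example uses the triangle with three special directions studied by Kiss and Somlai [KiS]. Let $q=p$ be odd and $K=\mathbb F_p$. Let $B$ consist of the functions on $\mathbb F_p^t$ with sum zero.

Write $[x]\in\{0,\dots,p-1\}$ for the integer representing $x$, and define
$$\kappa(x,y)=\frac{[x]+[y]-[x+y]}{p}+\frac12\,1_{x=0}\ \in\mathbb F_p .$$
The first term is the carry in the addition of $[x]$ and $[y]$.

Call a direction $(\alpha,\beta)$ *generic* if $\alpha$, $\beta$ and $\alpha+\beta$ are all nonzero. On a line with generic direction, each of $x$, $y$ and $x+y$ takes every value once. So $\kappa$ sums to $\frac{p-1}2+\frac12=0$ there. On the line $x=a$, with $a\ne0$, it sums to $a$.

For $z\in\mathbb F^{t-1}$ and $w\in\mathbb F^{n-t-1}$, put
$$f(x,y,z,w)=\kappa(x,y)\,1_{z=0}.$$
Fixing $x\ne0$ and $w$ gives $(p-1)p^{n-t-1}$ disjoint $t$-flats on which $f$ has nonzero sum. Every codeword differs from $f$ on each of them. So $p^t\delta(f,C)\ge1-1/p$.

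Let $T:\mathbb F^t\to Y$ be a uniform affine map, and condition on its $z$-coordinates. Their common linear part kills some vector $v\ne0$. With probability at least $1-3/p$, the linear part of the $(x,y)$-coordinates sends $v$ to a generic direction. In that case $f\circ T$ sums to zero on every line parallel to $v$, so $f\circ T\in B$.

The map $T$ fails to be injective with probability less than $p^{t-n}/(p-1)\le1/6$. Conditioning on injectivity, the flat test rejects with probability at most $\frac65\cdot\frac3p<\frac4p$. ∎

This example concerns the flat test. We do not know whether a different tester can remove the factor $q$ from the upper bound in Theorem 2(a).
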